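\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\partial^\bullet}
\newcommand{\E}{\mathcal E}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\LL}{\mathcal L_\eps}
\newcommand{\TT}{\mathsf T_\eps}
\newcommand{\V}{\mathbf V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The sharp interface limit for all time]{The sharp interface limit of the Cahn--Hilliard equation for all time, on fixed and evolving domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
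We prove that, in dimensions two and three, solutions of the Cahn--Hilliard equation converge along subsequences, globally in time, to weak solutions of the Mullins--Sekerka problem which satisfy the Gibbs--Thomson law with the correct surface tension. The initial data need only have bounded energy and admissible mass. Nothing is assumed about smoothness of the limit, multiplicity of the interface or convergence of the energies. The result covers bounded domains and evolving surfaces, with a smooth or a logarithmic potential. The main step is the Gibbs--Thomson law for chemical potentials bounded in $W^{1,p}$ with $p>d/2$, which was known for $p>d$. We also show by an example that the energies may fail to converge even for well-prepared data.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit of the Cahn--Hilliard equation as the width $\eps$ of its transition layers tends to zero. The expected limit is the Mullins--Sekerka problem. Its interfaces merge, pinch off and vanish, so a description of coarsening has to continue past singularities. There several layers may collapse onto one interface, and it has been unknown whether this changes the law of motion. We show that it does not.

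\subsection*{The model and main results}

Let $\Gamma(t)=\Phi_t(\Gamma_0)\subset\R^N$, $t\in[0,T]$, be a smooth family of compact connected $d$-dimensional submanifolds, with or without boundary, parametrised with velocity $\V$. Closed evolving surfaces in $\R^3$, flat tori and fixed smooth bounded domains in $\R^d$ are all included. We study the model of Caetano and Elliott \cite{CE21} in the scaling
\begin{equation}\label{CH}\tag{CH$_\eps$}
\md u_\eps+u_\eps\nabla_\Gamma\cdot\V=\Delta w_\eps,\qquad
w_\eps=-\eps\Delta u_\eps+\eps^{-1}F'(u_\eps),
\end{equation}
with homogeneous Neumann conditions for $u_\eps$ and $w_\eps$ if there is a boundary. A smooth advective velocity, tangent to the boundary, can be absorbed into the parametrisation. The energy is
\[
\E_\eps=\int_\Gamma e_\eps,\qquad e_\eps=\frac\eps2|\nabla u_\eps|^2+\frac1\eps F(u_\eps),
\]
and $\mu_\eps$ denotes the measure with density $e_\eps$.

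\medskip
\noindent\textbf{Assumption $\mathbf{(A_F)}$.} The potential $F$ is smooth on an open interval $I\supset[-1,1]$, vanishes at $\pm1$ and is positive elsewhere. There are $k>0$ and $\delta\in(0,\frac14)$ such that $F''(s)\ge k$ for $s\in I$ with $|s|\ge1-2\delta$.
\medskip

This is assumed throughout. It holds for $(s^2-1)^2/4$. It also holds for the logarithmic potential below the critical temperature, once its minimum value is subtracted and its minimisers are rescaled to $\pm1$. The surface tension is $\sigma=\int_{-1}^1\sqrt{2F}$.

Formally $u_\eps\to1$ in a region $\Omega(t)$ and $u_\eps\to-1$ outside it, and $w_\eps\to w^\pm$ in the two phases, where
\begin{equation}\label{MS}\tag{MS}
\Delta w^\pm=\pm\nabla_\Gamma\cdot\V,\qquad\quad
2v=\partial_\nu w^--\partial_\nu w^+\ \text{ and }\ 2w^\pm=\sigma H\ \text{ on }\partial\Omega(t).
\end{equation}
Here $\nu$ is the outer normal of $\Omega(t)$ in $\Gamma(t)$, $v$ is the normal velocity relative to $\V$, and $H$ is the mean curvature, positive for small balls. The last relation is the \emph{Gibbs--Thomson law}.

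For a set $\Omega$ of finite perimeter, let $\partial^*\Omega$ be its reduced boundary in the interior of $\Gamma$. We say that $\Omega$ \emph{has a mean curvature} if $\Hd$-almost all of $\partial^*\Omega$ is covered by countably many $C^2$ hypersurfaces. Then $H_\Omega(x)$ is the mean curvature of one of these through $x$, oriented by $\nu(x)$. Two $C^2$ hypersurfaces have second order contact almost everywhere on their intersection, so $H_\Omega$ is determined $\Hd$-a.e.\ by $\Omega$ alone.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and let $(u_\eps,w_\eps)$ be weak solutions of \eqref{CH} such that, for some $\E_0<\infty$ and $m<1$,
\begin{equation}\label{data}
\E_\eps(0)\le\E_0,\qquad \Big|\int_{\Gamma_0}u_\eps(0)\Big|\le m\,|\Gamma(t)|\quad\text{for all }t\in[0,T].
\end{equation}
Every sequence $\eps\to0$ has a subsequence along which $u_\eps\to u=2\chi_{\Omega(t)}-1$ in $C^0_{L^2}$ and $w_\eps\rightharpoonup w$ in $L^2_{H^1}$. The sets $\Omega(t)$ have uniformly bounded perimeter, and the following hold.
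\begin{itemize}
\item[(a)] For all smooth $\varphi$ with $\varphi(T)=0$,
\[
\int_0^T\!\!\int_{\Gamma(t)}\big(u\,\md\varphi-\nabla w\cdot\nabla\varphi\big)+\int_{\Gamma_0}u(0)\varphi(0)=0.
\]
\item[(b)] For a.e.\ $t$ the set $\Omega(t)$ has a mean curvature, and
\[
2w(t)=\sigma H_{\Omega(t)}\qquad\Hd\text{-a.e.\ on }\partial^*\Omega(t).
\]
\item[(c)] For a.e.\ $t$ there is a cluster point $\mu(t)$ of the measures $\mu_\eps(t)$ such that $(\Omega(t),w(t),\mu(t))$ satisfies the conclusions of Theorem \ref{thm:GT} below, with $\bar p=4$. If $\V=0$, then also
\[
\mu(t)(\Gamma)+\int_0^t\|\nabla w\|_{L^2}^2\le\limsup_{\eps\to0}\E_\eps(0).
\]
\end{itemize}
\end{theorem}

Part (a) is the weak form of the first two equations in \eqref{MS}. By (c), $H_{\Omega(t)}$ is also the mean curvature of an integral varifold containing the interface, so the Gibbs--Thomson law holds in the sense of R\"oger's existence theory \cite{Rog05}. The mass condition in \eqref{data} is the admissibility condition of \cite{CE21}, taken relative to the wells of $F$.

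The core of the proof is a statement at fixed time, valid in every dimension.

\begin{theorem}\label{thm:GT}
Let $\Gamma$ be fixed, $d\ge2$, $d/2<p<d$ and $\bar p=p(d-1)/(d-p)$. Let $u_\eps\in H^2(\Gamma)$, with values in $I$ and $F'(u_\eps)\in L^2$, satisfy the second equation of \eqref{CH} and the Neumann condition. Suppose that along a sequence $\eps\to0$ the energies are bounded and
\[
u_\eps\to2\chi_\Omega-1\ \text{in }L^1,\qquad w_\eps\rightharpoonup w\ \text{in }W^{1,p},\qquad\mu_\eps\overset*\rightharpoonup\mu .
\]
Then the following hold in the interior of $\Gamma$.
\begin{itemize}
\item[(i)] $\mu=\sigma\theta\,\Hd|_K$, where $K\supset\partial^*\Omega$ is closed and rectifiable and $\theta$ takes positive integer values. Moreover $w\in L^{\bar p}_{\rm loc}(\mu)$ and, for compactly supported $C^1$ vector fields $X$,
\begin{equation}\label{firstvar}
\int\dv_KX\,d\mu=2\int_{\partial^*\Omega}w\,X\cdot\nu\,d\Hd .
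\end{equation}
\item[(ii)] $\Omega$ has a mean curvature, and $2w=\sigma H_\Omega$ holds $\Hd$-a.e.\ on $\partial^*\Omega$.
\item[(iii)] At $\Hd$-a.e.\ point of $\partial^*\Omega$ where $w\ne0$, we have $\theta=1$ and $K$ is a $C^1$ hypersurface nearby.
\end{itemize}
\end{theorem}

As a consequence we obtain, for $d\le3$, the lower bound in the $H^1$ version of De Giorgi's conjecture proposed by Le \cite{Le08}; see Corollary \ref{cor:Le}.

\subsection*{Background and motivation}

Problem \eqref{MS} was derived formally by Pego \cite{Peg89}, and on evolving surfaces by O'Connor and Stinner \cite{OS16}. The analysis on evolving surfaces begun in \cite{CE21} has been continued at fixed $\eps$, for instance in \cite{CEGP23,ES24}.

On fixed domains, Alikakos, Bates and Chen \cite{ABC94} proved convergence for suitably constructed initial data while \eqref{MS} has a smooth solution, and Stoth \cite{Sto96} treated radial solutions. The general global result is due to Chen \cite{Che96}. His limit satisfies the Gibbs--Thomson law only up to an unknown factor, the multiplicity of the interface. The factor is usually removed by assuming, as Luckhaus and Sturzenhecker \cite{LS95} did for a time-discrete scheme, that
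\begin{equation}\label{EC}
\int_0^T\E_\eps(t)\,dt\longrightarrow\sigma\int_0^T\Hd(\partial^*\Omega(t))\,dt .
\end{equation}
Section \ref{sec:example} shows that \eqref{EC} can fail for \eqref{CH} even when the initial energies converge.

For Euclidean domains and smooth potentials, Theorem \ref{thm:GT}(i) is due to Tonegawa \cite{Ton05}, following \cite{HT00}. It gives $2w=\theta\sigma H$. The work closest to ours is that of R\"oger and Tonegawa \cite{RT08}, who removed $\theta$ for potentials bounded in $W^{1,p}$ with $p>d$. Such potentials converge uniformly, which permits comparison with a barrier. The Cahn--Hilliard flow only provides a bound in $H^1$, so their theorem does not apply to it in any dimension $d\ge2$. For sequences of sharp interfaces the range $p>d/2$ was reached by Sch\"atzle \cite{Sch01}, and this underlies \cite{Rog05}. Parts (ii) and (iii) of Theorem \ref{thm:GT} close the gap between these results. To our knowledge they are new, as is Theorem \ref{thm:main}(b), already for the quartic potential on a planar domain.

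An unbounded potential can stop any single barrier. We therefore slide a $(d-1)$-parameter family of barriers onto the solution and count, in cubes of side $\eps$, how many of them can be stopped. The resulting inequality is Proposition \ref{prop:contact}.

Several ingredients are borrowed. Measuring contact sets is the Alexandrov--Bakelman--Pucci method, which Savin \cite{Sav09} brought to phase transitions and which was used for varifolds in \cite{Sch01,San21}. The barrier profile comes from matched asymptotics and is also used in \cite{RT08}. The vector field in Lemma \ref{lem:mean} and the proof of Lemma \ref{lem:disc} adapt arguments of \cite{Che96,HT00}. Rectifiability and integrality are obtained by the methods of \cite{AS97} and \cite{All86}. The use of an intrinsic curvature to handle time-dependent subsequences follows \cite{Rog05}.

\subsection*{Structure of the paper}

Section \ref{sec:prelim} collects known results. Section \ref{sec:setup} defines weak solutions and proves bounds uniform in $\eps$. Section \ref{sec:contact} contains the contact estimate, and Section \ref{sec:GT} the proof of Theorem \ref{thm:GT}. We prove Theorem \ref{thm:main} in Section \ref{sec:limit}, and end with the example and some open questions.

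\subsection*{Notation}

The operators $\nabla$, $\dv$, $\Delta$ and the open balls $B_r(x)$ are those of $\Gamma$, and vector fields $X$ are tangential. In coordinates $x=(x',x_d)$, the symbol $B_r$ without a centre is a Euclidean ball about $0$, and $D$ is the Euclidean gradient in $x$. The mean of $v$ over $A$ is $(v)_A$. The spaces $L^2_{H^1}$, $C^0_{L^2}$, etc.\ are defined by pulling back to $\Gamma_0$, as in \cite{CE21}. Constants $c,C>0$ may change from line to line and do not depend on $\eps$, which is always taken small. For $d/2<p<d$ we write
\[
p^*=\frac{dp}{d-p}>d,\qquad\beta=2-\frac dp=1-\frac d{p^*}>0,
\]
and we fix $\kappa\in(d-1,\bar p)$. Finally, $\LL v=-\eps\Delta v+\eps^{-1}F'(v)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Profiles and the stress tensor}

Let $q_0$ solve $q_0''=F'(q_0)$ with $q_0(0)=0$ and $q_0(\pm\infty)=\pm1$. Then $q_0'>0$, $\int(q_0')^2=\sigma$, and $q_0$ and $q_0'$ approach their limits exponentially. The right-hand side of
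\[
-q_1''+F''(q_0)q_1=1-\tfrac2\sigma q_0'
\]
is orthogonal to $q_0'$. Hence there is a solution with $q_1,q_1'$ bounded and $q_1(\pm\infty)=1/F''(\pm1)$; see \cite[Section 4]{ABC94}. If $b\in\R$, $q=q_0+\eps bq_1$ and $|\nabla\rho|=1$, a Taylor expansion gives
\begin{equation}\label{profile}
\LL\big[q(\rho/\eps)\big]=b+\Big(-\Delta\rho-\frac{2b}\sigma\Big)q_0'(\rho/\eps)+O(\eps),
\end{equation}
with an error depending only on $F$, $b$ and $\sup|\Delta\rho|$.

The stress tensor $\TT=e_\eps\,\mathrm{Id}-\eps\nabla u_\eps\otimes\nabla u_\eps$ satisfies $\dv\TT=w_\eps\nabla u_\eps$. Thus, for $X\in C^1$ tangent to $\partial\Gamma$,
\begin{equation}\label{stress}
\int_\Gamma\TT:\nabla X=\int_\Gamma u_\eps\dv(w_\eps X).
\end{equation}

\subsection{Results from the literature}

Besides standard linear elliptic and parabolic estimates, we use the following.

\begin{itemize}
\item[(R1)] \cite{Mod87,Mod85} If $u_\eps\to2\chi_\Omega-1$ in $L^1$ and $\mu_\eps\overset*\rightharpoonup\mu$, then $\mu\ge\sigma\Hd|_{\partial^*\Omega}$. Every solution of $\Delta v=F'(v)$ on $\R^d$ with $|v|\le1$ satisfies $|\nabla v|^2\le2F(v)$.

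\item[(R2)] \cite[Theorem 8.18]{GT} If $v\ge0$ and $-\Delta v+C_0v\ge-\varphi$ in $B_{4R}$, for a metric uniformly comparable to the Euclidean one, then
$\int_{B_R}v\le C\big(\inf_{B_R}v+\|\varphi\|_{L^\kappa(B_{4R})}\big)$. This needs $\kappa>d/2$, which holds for our choice.

\item[(R3)] \cite[Chapters 3, 4]{Zie89} Let $1<p<d$ and let $w\in W^{1,p}$ be precisely represented. For $\Hd$-a.e.\ $x$,
\begin{equation}\label{leb}
r^{-d}\int_{B_r(x)}\big(|w-w(x)|^p+r^p|\nabla w|^p\big)\to0\qquad\text{as }r\to0.
\end{equation}
A strongly convergent sequence in $W^{1,p}$ has a subsequence converging $\Hd$-a.e. If $\mu(B_r(x))\le Cr^{d-1}$ locally uniformly, then $W^{1,p}$ embeds continuously in $L^{\bar p}_{\rm loc}(\mu)$.

\item[(R4)] \cite{All72} A $(d-1)$-varifold with locally bounded first variation and positive density almost everywhere is rectifiable. If it is integral and its first variation is given by a mean curvature in $L^s_{\rm loc}$ with $s>d-1$, then its support is a $C^1$ submanifold near each point of density one.

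\item[(R5)] \cite{All86}, see also \cite{DDG18}. Let $f_i\ge0$ be bounded in $L^1$ on a Euclidean ball, and suppose $\nabla f_i=\dv M_i+b_i$ with $M_i,b_i\to0$ in $L^1$. Then $(f_i)$ is precompact in $L^1_{\rm loc}$.

\item[(R6)] \cite{Men13} An integral $(d-1)$-varifold with locally bounded first variation is covered, up to a null set, by countably many $(d-1)$-dimensional $C^2$ submanifolds. On each of them its mean curvature vector agrees almost everywhere with that of the submanifold.
\end{itemize}

The Euclidean statements (R4) and (R6) apply in the interior of $\Gamma\subset\R^N$. Indeed, the inclusion adds only a bounded term normal to $\Gamma$ to the mean curvature, and the submanifolds in (R6) can be projected locally onto $\Gamma$.

\section{Problem setup and a priori estimates}\label{sec:setup}

A \emph{weak solution} of \eqref{CH} is a pair
\[
u_\eps\in H^1_{H^{-1}}\cap L^\infty_{H^1}\cap L^2_{H^2},\qquad w_\eps\in L^2_{H^1},
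\]
with $u_\eps\in I$ a.e.\ and $F'(u_\eps)\in L^2_{L^2}$, which satisfies both equations when tested with functions in $H^1(\Gamma(t))$, for a.e.\ $t$. For the initial energy, $F$ is extended to the endpoints of $I$ by its limits. Such solutions are constructed in \cite{CE21} on closed evolving surfaces, for the quartic and the logarithmic potential. On fixed domains their existence is classical. In this section we drop the index from $u_\eps$ and $w_\eps$.

\begin{lemma}\label{lem:energy}
For all $s<t$ in a subset of $[0,T]$ of full measure which contains $0$,
\[
\E_\eps(t)+\int_s^t\|\nabla w\|_{L^2}^2\le\E_\eps(s)+\int_s^tR,\qquad
R=\int_{\Gamma}\big(\TT:\nabla_\Gamma\V-uw\,\nabla_\Gamma\cdot\V\big).
\]
\end{lemma}

\begin{proof}
Pull back to $\Gamma_0$, write $\E^t$ for the energy in the metric at time $t$, and extend $u$ and the metric constantly to negative times. Put $\delta_\tau u=u(t)-u(t-\tau)$. Since $F''$ is bounded below, for a.e.\ $t$
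\[
\E^t[u(t)]-\E^t[u(t-\tau)]\le\int_{\Gamma(t)}w\,\delta_\tau u+\frac C\eps\|\delta_\tau u\|_{L^2}^2 .
\]
Add $(\E^t-\E^{t-\tau})[u(t-\tau)]$ to both sides, divide by $\tau$, integrate in time and let $\tau\to0$. The added term produces $\int\TT:\nabla_\Gamma\V$. The quadratic term disappears, because $\delta_\tau u\to0$ in $L^2_{H^1}$ while $\delta_\tau u/\tau$ is bounded in $L^2_{H^{-1}}$. The remaining term gives $\langle\md u,w\rangle=-\|\nabla w\|^2_{L^2}-\int uw\,\nabla_\Gamma\cdot\V$. This proves the claim for Lebesgue points of $\E_\eps$, and for $s=0$.
\end{proof}

On an evolving surface the mean of $w$ enters $R$. A global bound therefore requires an estimate for it that is almost linear in the energy.

\begin{lemma}\label{lem:mean}
Let $u\in H^2$ and $w\in H^1$ satisfy the second equation of \eqref{CH} on $\Gamma=\Gamma(t)$, with $|(u)_\Gamma|\le m<1$. Put $\E=2+\E_\eps$. There are $c,C>0$, uniform in $t$, such that $\eps\E\le c$ implies
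\[
\|u\|_{L^2}\le C,\qquad\|w\|_{L^2}\le C\big(\|\nabla w\|_{L^2}+\E\log\E\big).
\]
\end{lemma}

\begin{proof}
Let $v=-1+\frac2\sigma\int_{-1}^{\hat u}\sqrt{2F}$, where $\hat u$ is the truncation of $u$ to $[-1,1]$. Since $F(s)\ge c(|s|-1)^2$,
\begin{equation}\label{MM}
|v|\le1,\qquad\|\nabla v\|_{L^1}\le C\E,\qquad\|u-v\|_{L^2}+\big\||u|-1\big\|_{L^2}\le C\sqrt{\eps\E}.
\end{equation}
The Neumann heat semigroup satisfies $\|\nabla^je^{s\Delta}\varphi\|_{L^\infty}\le Cs^{-j/2}e^{-cs}\|\varphi\|_{L^\infty}$ for $j=1,2$. By duality, $\|e^{\tau\Delta}v-v\|_{L^1}\le C\sqrt\tau\|\nabla v\|_{L^1}$. For $\tau\le\frac12$ set $X=-\int_\tau^\infty\nabla e^{s\Delta}v\,ds$. This field is tangent to $\partial\Gamma$, and
\[
\dv X=e^{\tau\Delta}v-(v)_\Gamma,\qquad|X|+|\dv X|\le C,\qquad|\nabla X|\le C\log(1/\tau).
\]
By \eqref{MM},
\[
\int_\Gamma u\dv X\ge(1-m^2)|\Gamma|-C\sqrt\tau\,\E-C\sqrt{\eps\E}.
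\]
This is at least $\frac12(1-m^2)|\Gamma|$ if $\eps\E$ is small and $\sqrt\tau$ is a small multiple of $1/\E$. Now \eqref{stress} gives
\[
(w)_\Gamma\int_\Gamma u\dv X=\int_\Gamma\TT:\nabla X-\int_\Gamma u\dv\big((w-(w)_\Gamma)X\big),
\]
and Poincar\'e's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:apriori}
Under \eqref{data},
\[
\sup_{[0,T]}\E_\eps+\int_0^T\big(\|w\|_{H^1}^2+\|\md u\|_{H^{-1}}^2\big)\le C .
\]
Moreover $\E_\eps(t)\le\E_\eps(s)+C(t-s)$ for $s<t$ as in Lemma \ref{lem:energy}.
\end{proposition}

\begin{proof}
The integral of $u$ is conserved, so $|(u)_{\Gamma(t)}|\le m$. Let
\[
y(t)=2+\E_\eps(0)+\int_0^t\big(R-\tfrac12\|\nabla w\|_{L^2}^2\big).
\]
By Lemma \ref{lem:energy}, $2+\E_\eps(t)+\frac12\int_0^t\|\nabla w\|^2_{L^2}\le y(t)$ a.e. As long as $\eps y\le c$, Lemma \ref{lem:mean} gives $R\le\frac12\|\nabla w\|_{L^2}^2+Cy\log y$. Hence $y'\le Cy\log y$ and $\log y\le e^{CT}\log(2+\E_0)$. For small $\eps$ the condition $\eps y\le c$ therefore holds on all of $[0,T]$. The energy bound extends to every $t$ by lower semicontinuity. The other claims follow from the two lemmas and the first equation of \eqref{CH}.
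\end{proof}

\section{The contact estimate}\label{sec:contact}

In this section and the next we assume the hypotheses of Theorem \ref{thm:GT}. We may pass to subsequences, since the conclusions concern only $\Omega$, $w$ and $\mu$. Replacing $(u_\eps,w_\eps,F(s))$ by $(-u_\eps,-w_\eps,F(-s))$ preserves the hypotheses and exchanges the phases. We refer to this as \emph{symmetry}.

\subsection{Confining the potential to the transition layer}

Fix $a\in\R$ and define $h_\eps\ge0$ and $U_\eps$ by
\[
(k-\eps^2\Delta)h_\eps=|w_\eps-a|,\qquad U_\eps=u_\eps-\eps h_\eps,
\]
with the Neumann condition for $h_\eps$.

\begin{lemma}\label{lem:corr}
We have $\eps h_\eps\to0$ uniformly, $h_\eps\rightharpoonup h=|w-a|/k$ in $W^{1,p}$, and $\sup|u_\eps|\le1+o(1)$. When lengths are measured in units of $\eps$, the functions $u_\eps$ are bounded in $C^{1,\beta}$. Finally $U_\eps\in W^{2,p^*}$ and
\begin{equation}\label{sub}
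\LL U_\eps\le a+Ch_\eps\,\chi_{\{|U_\eps|\le1-\delta\}},
\end{equation}
where $C$ depends only on $F$.
\end{lemma}

\begin{proof}
The resolvent estimate $\|h_\eps\|_{L^{p^*}}+\eps^2\|h_\eps\|_{W^{2,p^*}}\le C$ and interpolation give $\eps h_\eps\le C\eps^\beta$. The operators $k(k-\eps^2\Delta)^{-1}$ converge strongly to the identity on $L^p$. They are uniformly bounded on $W^{1,p}$, which is the domain of $(1-\Delta)^{1/2}$. This gives the weak convergence. Next,
\begin{equation}\label{sub0}
-\eps\Delta U_\eps=w_\eps-|w_\eps-a|+kh_\eps-\eps^{-1}F'(u_\eps)\le a+kh_\eps-\eps^{-1}F'(u_\eps).
\end{equation}
Take first $a=0$. Where $U_\eps>1$ we have $F'(u_\eps)\ge k(U_\eps-1)+k\eps h_\eps$, so testing with $(U_\eps-1)_+$ shows $U_\eps\le1$. By symmetry $|u_\eps|\le1+C\eps^\beta$, so $u_\eps$ stays in a compact subset of $I$. In units of $\eps$ the equation reads $-\Delta u_\eps+F'(u_\eps)=\eps w_\eps$, and its right-hand side is $O(\eps^\beta)$ in $L^{p^*}$. Elliptic estimates give the stated regularity.

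For general $a$, \eqref{sub0} gives $\LL U_\eps\le a+(k-F''(s))h_\eps$ for some $s$ between $U_\eps$ and $u_\eps$. If $|U_\eps|>1-\delta$, then $F''(s)\ge k$. This proves \eqref{sub}.
\end{proof}

Let $K_\eps=\{|u_\eps|\le1-\delta/2\}$. Along a subsequence these sets converge to a closed set $K$: every point of $K$ is a limit of points of $K_\eps$, and every cluster point of such points lies in $K$. The complement of $K$ splits into open sets $O^+$ and $O^-$, with $\pm u_\eps>1-\delta/2$ on each compact subset of $O^\pm$ for small $\eps$. We put
\[
Z=K\cup O^+ ,
\]
and we let $K^{\rm t}$ be the set of points of $K$ that lie on the boundary of a geodesic ball contained in $O^-$. It is a countable union of compact sets.

\subsection{Rescaling}

Take normal coordinates on a ball $B_{30r}(x_0)$ not meeting $\partial\Gamma$, and divide lengths by $r$. The equation and \eqref{sub} keep their form on $B_{30}$, with $(\eps,w_\eps,h_\eps,a,\mu_\eps)$ replaced by $(\eps/r,\,rw_\eps,\,rh_\eps,\,ra,\,r^{1-d}\mu_\eps)$. By Sobolev's inequality the rescaled functions satisfy
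\begin{equation}\label{small}
\|w_\eps\|_{W^{1,p}(B_{30})}+\|h_\eps\|_{W^{1,p}(B_{30})}\le Cr^\beta .
\end{equation}

A \emph{local sequence} is a sequence with bounded energy on $B_{30}$ obtained in one of two ways. Either the coordinates and a small radius $r$ are fixed, or $a=0$ and the centres and radii depend on $\eps$, with $r\to0$ and $\eps/r\to0$. We keep the same notation for rescaled objects. Along a subsequence the metrics $g_\eps$ converge smoothly to a metric $g$, which is as close to the Euclidean one as we wish, and $h,\mu,K,O^\pm,Z,K^{\rm t}$ are defined as limits in the same way as above. In the first case they are simply the rescalings of the original objects.

\subsection{Sliding a family of barriers}

\begin{proposition}[Contact estimate]\label{prop:contact}
Consider a local sequence and a closed ball $Y\subset\R^{d-1}$. Let $\rho^\eps_y(x)$ be smooth functions of $(x,y)\in\overline B_2\times Y$ with $|\nabla\rho^\eps_y|_{g_\eps}=1$, converging in $C^3$ to $\rho_y(x)$. Suppose that, for some $\eta>0$ and $\lambda\ge0$ and all $y,\tilde y\in Y$:
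\begin{itemize}
\item[(C1)] $\partial_d\rho_y\le-\frac12$ and $|D\rho_y-D\rho_{\tilde y}|\ge\frac1{20}|y-\tilde y|$ on $B_2$;
\item[(C2)] $-\Delta\rho_y\ge2(a+\eta)/\sigma-\lambda$ on $B_2$;
\item[(C3)] $0\in Z$, and $\rho_y>\rho_y(0)$ on $Z\cap\partial B_1$.
\end{itemize}
Let $\mathcal C$ be the set of points at which some $\rho_y$ attains its minimum over $Z\cap\overline B_1$. Then $\mathcal C$ is a compact subset of $K\cap B_1$ and
\begin{equation}\label{ABP}
|Y|\le C\lambda^{d-1}\mu(\mathcal C)+C\|h\|_{W^{1,p}(B_3)}^{d-1}.
\end{equation}
The constant depends only on $d$, $p$, $F$ and an upper bound for $\lambda/\eta$.
\end{proposition}

\begin{proof}
The set $\mathcal C$ is compact and lies in $B_1$ by (C3). It does not meet the open set $O^+$, because $\nabla\rho_y\ne0$. Below, the smallness required of $\eps$ may depend on all the data.

\smallskip
\emph{Step 1: bounds in the pure phases.} Put $c^\pm=\pm1+\eps(a+\eta/2)/F''(\pm1)$. We claim that
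\begin{equation}\label{pure}
U_\eps<c^+\ \text{ on }\overline B_1,\qquad U_\eps<c^-\ \text{ on any given compact subset of }O^-.
\end{equation}
Define $\tilde c^\pm$ in the same way with $\eta/4$ in place of $\eta/2$, so that $F'(\tilde c^\pm)\ge\eps a$. By \eqref{sub} and convexity near the wells,
\[
(k-\eps^2\Delta)(U_\eps-\tilde c^\pm)\le0\quad\text{where }U_\eps>\tilde c^\pm ,
\]
on $B_2$ for the upper sign and locally in $O^-$ for the lower sign. On a ball of fixed radius about a point $x_1$, compare with the supersolution $A(|x-x_1|^2+A\eps^2)$, with $A$ large. This gives $U_\eps(x_1)\le\tilde c^\pm+O(\eps^2)$, and \eqref{pure} follows.

\smallskip
\emph{Step 2: first contact.} Let $q=q_0+\eps(a+\eta)q_1$. The behaviour of $q_0$ and $q_1$ at infinity shows that
\begin{equation}\label{qtails}
q>c^-\ \text{ on }\R,\qquad q>c^+\ \text{ on }[\eps^{-1/2},\infty).
\end{equation}
So $q((\rho_y^\eps-\ell)/\eps)>U_\eps$ on $\overline B_1$ when $\ell$ is very negative. Increase $\ell$ up to the first value $\ell_y$ at which equality occurs somewhere in $\overline B_1$.

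To see that this happens, note that every point of $\mathcal C$ is within $o(1)$ of a point $\tilde x\in K_\eps\cap B_1$, where $U_\eps(\tilde x)\ge-1+\delta/4$. The strict inequality fails at $\tilde x$ for $\ell=\rho_y^\eps(\tilde x)+\eps^{1/2}$. Hence $\ell_y$ exists and
\[
\ell_y\le\min_{Z\cap\overline B_1}\rho_y+o(1),\qquad\text{uniformly in }y .
\]
Write $s_y=(\rho_y^\eps-\ell_y)/\eps$ and $\Psi_y=q(s_y)$, and choose a contact point $x_y$. Thus
\[
\Psi_y\ge U_\eps\ \text{ on }\overline B_1,\qquad\Psi_y(x_y)=U_\eps(x_y).
\]
By \eqref{pure} and \eqref{qtails}, $\dist(x_y,Z)\to0$ uniformly and $\rho_y^\eps(x_y)\le\ell_y+\eps^{1/2}$. It follows that all cluster points of contact points lie in $\mathcal C$, that is,
\begin{equation}\label{toC}
\sup_{y\in Y}\dist(x_y,\mathcal C)\to0 .
\end{equation}
In particular the contact points stay away from $\partial B_1$.

\smallskip
\emph{Step 3: contact occurs in the transition layer.} By \eqref{profile}, (C2) and \eqref{sub},
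\begin{equation}\label{diff}
\LL\Psi_y-\LL U_\eps\ge\frac\eta2-\lambda q_0'(s_y)-Ch_\eps\chi_{\{|U_\eps|\le1-\delta\}} .
\end{equation}
Choose $S$, depending only on $F$ and the bound for $\lambda/\eta$, such that $\lambda q_0'(s)\le\eta/4$ and $|q_0(s)|\ge1-\delta/2$ for $|s|\ge S$. Suppose $|s_y(x_y)|>S$. Then the right-hand side of \eqref{diff} is at least $\eta/4$ near $x_y$. The continuous function $F'(\Psi_y)-F'(U_\eps)$ vanishes at $x_y$, so $-\eps\Delta(\Psi_y-U_\eps)\ge\eta/8$ in a smaller neighbourhood. This is impossible at an interior minimum. Hence
\begin{equation}\label{layer}
|s_y(x_y)|\le S .
\end{equation}

\smallskip
\emph{Step 4: one cube stops few barriers.} Partition $\R^d$ into coordinate cubes of side $\eps$. For such a cube $Q$ let $Y_Q=\{y:x_y\in Q\}$, and let $\mathcal Q$ be the collection of cubes with $Y_Q\neq\emptyset$. Let $Q^*$ be the concentric Euclidean ball of radius $4d\eps$, and put $h_Q=(h_\eps^\kappa)_{Q^*}^{1/\kappa}$.

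For $y\in Y_Q$ the function $v=\Psi_y-U_\eps$ is nonnegative on $Q^*$ and vanishes at $x_y\in Q$. By \eqref{diff}, $-\eps^2\Delta v+Cv\ge-C\eps(\lambda+h_\eps)$. Applying (R2) at scale $\eps$ gives
\begin{equation}\label{harnack}
\big(|\Psi_y-U_\eps|\big)_Q\le C\eps(\lambda+h_Q).
\end{equation}
Now let $y,\tilde y\in Y_Q$. By \eqref{layer}, $s_y$ and $s_{\tilde y}$ map $Q$ into $[-S-2d,S+2d]$, where $q'\ge c$. Adding \eqref{harnack} for $y$ and $\tilde y$, we obtain
\[
\big(|\rho^\eps_y-\rho^\eps_{\tilde y}-\ell_y+\ell_{\tilde y}|\big)_Q\le C\eps^2(\lambda+h_Q).
\]
The function inside the modulus has gradient at least $|y-\tilde y|/40$ by (C1), and its Hessian is $O(|y-\tilde y|)$. For small $\eps$ the left-hand side is therefore at least $c\eps|y-\tilde y|$, with $c=c(d)$. Thus $\operatorname{diam}Y_Q\le C\eps(\lambda+h_Q)$. The sets $Y_Q$ cover $Y$, so
\begin{equation}\label{count}
|Y|\le C\lambda^{d-1}\,\eps^{d-1}\#\mathcal Q+C\sum_{Q\in\mathcal Q}\eps^{d-1}h_Q^{d-1}.
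\end{equation}

\smallskip
\emph{Step 5: the first term in \eqref{count}.} Since $\eps h_\eps\to0$ uniformly, \eqref{harnack} shows that $(|u_\eps-q_0(s_y)|)_Q\to0$, uniformly for $Q\in\mathcal Q$ and $y\in Y_Q$. Hence $(F(u_\eps))_Q\ge c$ and $\mu_\eps(Q)\ge c\eps^{d-1}$. By \eqref{toC} and the compactness of $\mathcal C$,
\[
\limsup_{\eps\to0}\eps^{d-1}\#\mathcal Q\le C\mu(\mathcal C).
\]

\smallskip
\emph{Step 6: the second term.} For any $y,\tilde y\in Y$ we have $\Psi_y(x_{\tilde y})\ge U_\eps(x_{\tilde y})=\Psi_{\tilde y}(x_{\tilde y})$. By \eqref{layer} this forces $s_y(x_{\tilde y})\ge-S-1$, and so $\rho_y^\eps(x_{\tilde y})\ge\rho^\eps_y(x_y)-C\eps$. If the two points lie in the same vertical column of cubes, (C1) shows that $x_{\tilde y}$ is at most $C\eps$ higher than $x_y$. Exchanging $y$ and $\tilde y$, we see that each column contains at most $C$ cubes of $\mathcal Q$.

Thus $\eps^{d-1}\#\mathcal Q\le C$, and the horizontal projections of the balls $Q^*$ have bounded overlap. By H\"older's inequality,
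\[
\sum_{\mathcal Q}\eps^{d-1}h_Q^{d-1}\le C\Big(\sum_{\mathcal Q}\eps^{d-1}h_Q^\kappa\Big)^{\frac{d-1}\kappa}\le C[h_\eps]^{d-1},\qquad
[\varphi]^\kappa:=\int_{|x'|<2}\,\sup_{|x_d|<2}|\varphi|^\kappa\,dx'.
\]
Integration along vertical lines gives
\[
[\varphi]^\kappa\le C\int_{B_3}\big(|\varphi|^\kappa+|\varphi|^{\kappa-1}|D\varphi|\big).
\]
The condition $\kappa<\bar p$ is equivalent to $(\kappa-1)p/(p-1)<p^*$, and it implies $\kappa<p^*$. By the theorems of Sobolev and Rellich, $[h]\le C\|h\|_{W^{1,p}(B_3)}$ and $[h_\eps-h]\to0$. Letting $\eps\to0$ in \eqref{count} proves \eqref{ABP}.
\end{proof}

\subsection{Density bounds}

\begin{corollary}\label{cor:ball}
There is $c>0$ with the following property. Consider a local sequence with $a=0$ and $\|h\|_{W^{1,p}(B_3)}\le c$. If $0\in K$ and the geodesic ball of radius $10$ about $10e_d$ lies in $O^-$, then $\mu(K^{\rm t}\cap B_1)\ge c$.
\end{corollary}

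\begin{proof}
Let $\rho^\eps_y$ be the $g_\eps$-distance to the point $(y,5)$. Suppose first that $g$ is Euclidean. A point $x\in Z\cap\partial B_1$ has $x_d\le\frac1{20}$, so $\rho_0(x)^2\ge25.5>\rho_0(0)^2$. On $B_2$ we have $\partial_d\rho_0\le-\frac45$, and the derivative of $D\rho_y$ at $y=0$ in any unit direction of $y$ has length at least $\frac1{10}$. Hence (C1) and (C3) hold for a fixed small ball $Y$ about $0$, and for all $g$ close to the Euclidean metric. Condition (C2) holds with $\eta=1$ and a fixed $\lambda$.

A local minimum point on $Z$ of a distance function is touched by a small ball in $O^-$. So $\mathcal C\subset K^{\rm t}$, and the claim follows from \eqref{ABP}.
\end{proof}

\begin{lemma}\label{lem:lower}
There are $c_0,r_0>0$ such that $\mu(\overline{B_r(x)})\ge c_0r^{d-1}$ whenever $x\in K$ and $r<\min\{r_0,\dist(x,\partial\Gamma)\}$.
\end{lemma}

\begin{proof}
We first claim that there is $c_1\in(0,1)$ with this property: if $\eps/c_1\le\varrho\le c_1$, and $x\in K_\eps$ lies on the boundary of a ball of radius $\varrho$ disjoint from $K_\eps$, with $\dist(x,\partial\Gamma)\ge3\varrho$, then
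\begin{equation}\label{hole}
\mu_\eps(B_{3\varrho}(x))\ge c_1\varrho^{d-1}.
\end{equation}
Otherwise there are counterexamples with $c_1\to0$, so that $\varrho\to0$ and $\eps/\varrho\to0$. By symmetry we may assume $u_\eps<0$ on the balls. Rescale by $\varrho/10$ about $x$, placing the centre of the ball at $10e_d$. We obtain a local sequence with $\mu=0$ and, by \eqref{small}, $h=0$. This contradicts Corollary \ref{cor:ball}.

We now prove $\mu_\eps(B_r(x))\ge c_0r^{d-1}$ for $x\in K_\eps$ and $\eps\le r\le\min\{c_1,\dist(x,\partial\Gamma)\}$, which gives the lemma. Fix a large number $L$. For $r\le L\eps/c_1$ the bound holds, with $c_0$ small, because $|\nabla u_\eps|\le C/\eps$. For larger $r$, assume inductively that it holds at radius $r/L$.

If every point of $B_{r/8}(x)$ is within $r/L$ of $K_\eps$, then $B_{r/2}(x)$ contains at least $cL^d$ disjoint balls of radius $r/L$ centred on $K_\eps$. Hence $\mu_\eps(B_r(x))\ge cLc_0r^{d-1}$, and we choose $L$ with $cL\ge1$.

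Otherwise some $z\in B_{r/8}(x)$ has $\varrho=\dist(z,K_\eps)\in(r/L,r/8]$. Then \eqref{hole}, at a point of $K_\eps$ nearest to $z$, gives $\mu_\eps(B_r(x))\ge c_1(r/L)^{d-1}$. The induction closes if $c_0\le c_1L^{1-d}$.
\end{proof}

\section{The Gibbs--Thomson law}\label{sec:GT}

All statements in this section are local in the interior of $\Gamma$.

\subsection{The limit of the energy measures}

We first prove Theorem \ref{thm:GT}(i), since the result of \cite{Ton05} is stated for Euclidean domains. Let $\xi_\eps=\frac\eps2|\nabla u_\eps|^2-\frac1\eps F(u_\eps)$.

\begin{lemma}\label{lem:disc}
For $0<\alpha\le\delta$ and $0\le\varphi\in C_c^1$,
\begin{equation}\label{tail}
\int_{\{|u_\eps|>1-\alpha\}}\varphi\,d\mu_\eps\le C\alpha\int_{\{|u_\eps|\le1-\alpha\}}\varphi\,d\mu_\eps+o(1),
\end{equation}
where $C$ depends only on $F$. Moreover $\mu$ is supported in $K$, and $(\xi_\eps)_+\to0$ in $L^1_{\rm loc}$.
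\end{lemma}

\begin{proof}
Let $\zeta(s)=s\mp1$ for $\pm s\ge1-\alpha$, and $\zeta(s)=-\alpha s/(1-\alpha)$ in between. The functions $\zeta(u_\eps)$ are bounded and tend to zero in measure. Testing the equation with $\varphi\zeta(u_\eps)$ therefore gives
\[
\int\varphi\big(\eps\zeta'(u_\eps)|\nabla u_\eps|^2+\eps^{-1}F'(u_\eps)\zeta(u_\eps)\big)=o(1).
\]
For $|s|>1-\alpha$ we have $\zeta'=1$ and, by convexity, $F'\zeta\ge F$. For $|s|\le1-\alpha$ we have $\zeta'\ge-2\alpha$ and $F'\zeta\ge-C\alpha F$, because $F'\zeta\ge0$ when $|s|\ge1-\delta$. This proves \eqref{tail}. The choice $\alpha=\delta/2$ shows that $\mu$ vanishes off $K$.

In units of $\eps$, and about arbitrary centres in a compact set, subsequences of $u_\eps$ converge in $C^1_{\rm loc}$ to entire solutions of $\Delta v=F'(v)$ with $|v|\le1$. By (R1), $\eps(\xi_\eps)_+\to0$ locally uniformly. The set $\{|u_\eps|\le1-\alpha\}$ has volume at most $C_\alpha\eps$, so the integral of $\varphi(\xi_\eps)_+$ over it tends to zero. The integral over its complement is at most $C\alpha+o(1)$ by \eqref{tail}. Now let $\alpha\to0$.
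\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GT}(i)]
\emph{Upper density.} We have $\eps|\nabla u_\eps|^2=e_\eps+\xi_\eps$. By Lemma \ref{lem:disc}, along a subsequence $\TT\overset*\rightharpoonup A\mu$, where $A$ is symmetric, $0\le A\le\mathrm{Id}$ and $\tr A\ge d-1$. By \eqref{stress},
\begin{equation}\label{limstress}
\int A:\nabla X\,d\mu=2\int_\Omega\dv(wX).
\end{equation}
Let $\varrho$ be the distance to a point $x$. Take $X=\psi(\varrho/r)\varrho\nabla\varrho$, with $\psi$ smooth, nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $J(r)=\int\psi(\varrho/r)\,d\mu$ we get
\[
(d-1-Cr)J-rJ'\le C\int_{B_r(x)}\big(|w|+r|\nabla w|\big)\le Cr^{d-1+\beta}.
\]
Hence $(e^{Cr}r^{1-d}J)'\ge-Cr^{\beta-1}$. Integrating this and using Lemma \ref{lem:lower}, we find
\begin{equation}\label{ahlfors}
cr^{d-1}\le\mu(B_r(x))\le Cr^{d-1}
\end{equation}
for small $r$, locally uniformly in $x\in K$. By (R3), $w\in L^{\bar p}_{\rm loc}(\mu)$. By (R1) and smooth approximation of $w$, the right-hand sides of \eqref{limstress} and \eqref{firstvar} agree. Also $\partial^*\Omega\subset K$.

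\smallskip
\emph{Rectifiability.} Let $x_0\in K$ be a $\mu$-Lebesgue point of $A$. By \eqref{ahlfors}, the rescalings of $\mu$ about $x_0$ have a nonzero cluster point $\tau$ as $r\to0$, with $\tau(B_R)\le CR^{d-1}$ for all $R$. The right-hand side of \eqref{limstress} vanishes in this limit by \eqref{small}, so $A(x_0)\nabla\tau=0$. If $A(x_0)$ were invertible, $\tau$ would be a multiple of Lebesgue measure, contradicting its growth. So $A(x_0)$ has a zero eigenvalue, and the bounds on $A$ make it the orthogonal projection onto a hyperplane.

Thus $(\mu,A)$ is a varifold with locally bounded first variation and positive density. By (R4) and \eqref{ahlfors}, $K$ is rectifiable, $\mu=\sigma\theta\Hd|_K$ with $\theta>0$, and $A$ is the projection onto the tangent plane. This proves \eqref{firstvar}. Since $\tr A=d-1$, we also have $\xi_\eps\overset*\rightharpoonup0$, and hence $\xi_\eps\to0$ in $L^1_{\rm loc}$ by Lemma \ref{lem:disc}.

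\smallskip
\emph{Integrality.} Let $x_0$ be a Lebesgue point of $A$ at which $\mu$ has the tangent plane $\{x_d=0\}$, and write $\theta=\theta(x_0)$. Fix $\alpha\le\delta$. Rescale about $x_0$ with radii that tend to zero sufficiently slowly as $\eps\to0$. We then have $\mu_\eps\overset*\rightharpoonup\sigma\theta\Hd|_{\{x_d=0\}}$,
\[
|\xi_\eps|+\eps|D'u_\eps|^2\to0\ \text{ in }L^1(B_3),\qquad
\limsup\mu_\eps\big(B_3\cap\{|u_\eps|>1-\alpha\}\big)\le C\theta\alpha,
\]
where $D'$ is the horizontal gradient.

Take $0\le\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put $f_\eps(x')=\int\psi(x_d)e_\eps\,dx_d$ for $|x'|<1$. Use \eqref{stress} with horizontal fields $\psi(x_d)X'(x')$. Every term other than $\int f_\eps\dv X'$ contains $D'u_\eps$, or $w_\eps$ or its gradient, or the deviation of the metric from the Euclidean one. It follows that $D'f_\eps=\dv M_\eps+b_\eps$ with $M_\eps,b_\eps\to0$ in $L^1$. By (R5), $f_\eps\to\sigma\theta$ in $L^1_{\rm loc}$.

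By Fatou's lemma we can choose one segment $\{x'\}\times(-2,2)$ and a subsequence such that, on this segment:
\begin{itemize}
\item the energy in $\{|x_d|\le1\}$ tends to $\sigma\theta$, and that in $\{|x_d|\ge\frac12\}$ tends to zero;
\item the energy in $\{|u_\eps|>1-\alpha\}$ is at most $C\theta\alpha$;
\item the function $v(s)=u_\eps(x',\eps s)$ satisfies $\int|(v')^2-2F(v)|\,ds\to0$.
\end{itemize}
The functions $v$ are bounded in $C^{1,\beta}$, so $(v')^2-2F(v)\to0$ uniformly and $|v(\pm1/\eps)|>1-\alpha$. Hence $v'\neq0$ on $\{|v|\le1-\alpha\}$, and each component of this set in $(-1/\eps,1/\eps)$ is a monotone passage between $-1+\alpha$ and $1-\alpha$. Each passage carries energy $\int_{-1+\alpha}^{1-\alpha}\sqrt{2F}+o(1)$. So $\theta$ is within $C\theta\alpha$ of an integer, and we let $\alpha\to0$.
\end{proof}

\subsection{Touching balls and the curvature identity}

\begin{lemma}\label{lem:touch}
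$\Hd$-almost every point of $\partial^*\Omega$ belongs to $K^{\rm t}$.
\end{lemma}

\begin{proof}
At $\Hd$-a.e.\ $x_0\in\partial^*\Omega$ the measure $\mu$ has the tangent plane $\nu(x_0)^\perp$. By Lemma \ref{lem:lower}, $K\cap B_{3r}(x_0)$ then lies within $o(r)$ of this plane. For small $r$ the point $z=\exp_{x_0}(r\nu(x_0))$ therefore has $\varrho=\dist(z,K)\in[r/2,r]$. The ball $B_\varrho(z)$ lies in $O^-$, since $\Omega$ blows up to the opposite half-space.

Rescale by $\varrho/10$ about a point of $K$ nearest to $z$. By \eqref{small}, Corollary \ref{cor:ball} applies for small $r$. Together with \eqref{ahlfors} it gives
\[
\liminf_{r\to0}\frac{\mu(K^{\rm t}\cap B_{3r}(x_0))}{\mu(B_{3r}(x_0))}>0 .
\]
By the Lebesgue--Besicovitch theorem this ratio tends to zero at $\mu$-a.e.\ point outside $K^{\rm t}$. The lemma follows from (R1).
\end{proof}

\begin{proposition}\label{prop:law}
Let $\Sigma$ be a $C^2$ hypersurface with unit normal $\nu_\Sigma$ and mean curvature $H_\Sigma=\dv_\Sigma\nu_\Sigma$. Then $\sigma H_\Sigma=2w$ at $\Hd$-a.e.\ point of $\Sigma\cap\partial^*\Omega$ where $\nu=\nu_\Sigma$.
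\end{proposition}

\begin{proof}
By symmetry it suffices to prove $\sigma H_\Sigma\le2w$.

\smallskip
\emph{Step 1: a second order bound for $Z$.} A ball in $O^-$ touching a point $x\in\partial^*\Omega$ must have inner normal $\nu(x)$ there. Let $A_j$ be the set of points of $\Sigma\cap\partial^*\Omega$ with $\nu=\nu_\Sigma$ that are touched by such a ball of radius $1/j$. By Lemma \ref{lem:touch} and (R3), we need only consider a point $x_0\in A_j$ at which $A_j$ has density one in $\Sigma$ and \eqref{leb} holds.

Use normal coordinates at $x_0$ with $\nu(x_0)=e_d$. Then $\Sigma$ is locally the graph of a function $\psi(x')=P(x')+o(|x'|^2)$, where $P$ is a quadratic form. The ball at a nearby point $\tilde x\in A_j$ is tangent to $\Sigma$ from above. So, in a neighbourhood of $0$ depending only on $j$ and $\Sigma$, every $x\in Z$ satisfies $x_d\le\psi(x')+C_j|x'-\tilde x'|^2$. By density we can choose $\tilde x$ with $|x'-\tilde x'|=o(|x'|)$. Hence
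\begin{equation}\label{second}
x_d\le P(x')+o(|x'|^2)\qquad\text{for }x\in Z\text{ near }0 .
\end{equation}

\smallskip
\emph{Step 2: the barriers.} Put $a=w(x_0)$ and suppose that $\sigma H_\Sigma(x_0)>2a$. For $\gamma>0$ and small $y\in\R^{d-1}$, let $\rho_y$ be the signed geodesic distance to the graph
\[
x_d=P(x')+\gamma|x'|^2+y\cdot x',
\]
taken positive below it. This is a smooth function of $(x,y)$ near $(0,0)$, with
\[
\rho_y(0)=0,\qquad D\rho_y(0)=\frac{(y,-1)}{\sqrt{1+|y|^2}},\qquad-\Delta\rho_0(0)=H_\Sigma(x_0)-2(d-1)\gamma .
\]
We can therefore fix $\gamma,\eta>0$ such that the inequalities in (C1), and those in (C2) with $\lambda=0$, hold for $(x,y)$ near $(0,0)$.

Let $r$ be small and $Y=\{|y|\le\gamma r/4\}$. We claim that $\rho_y(x)>0$ for $y\in Y$ and $x\in Z\cap\partial B_r$. If $|x'|\ge r/2$, this follows from \eqref{second}, because $\gamma|x'|^2+y\cdot x'\ge\gamma r^2/8$. If $|x'|<r/2$, then $|x_d|\ge r/2$, so \eqref{second} forces $x_d\le-r/2$ and again $x$ lies below the graph.

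\smallskip
\emph{Step 3: conclusion.} Rescale by $r$. The functions $r^{-1}\rho_y(rx)$ satisfy (C1)--(C3) with $ra$ and $r\eta$ in place of $a$ and $\eta$, and with $\lambda=0$. In particular the constant in \eqref{ABP} does not depend on $r$. By Lemma \ref{lem:corr} the rescaled function $h$ is $r|w(rx)-a|/k$, and by \eqref{leb} its norm in $W^{1,p}(B_3)$ is $o(r)$. So \eqref{ABP} gives
\[
c(\gamma r)^{d-1}=|Y|\le o(r^{d-1}),
\]
which is false for small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GT}(ii) and (iii)]
By (i) and (R6), $\Omega$ has a mean curvature. Proposition \ref{prop:law}, applied locally to the covering hypersurfaces with both orientations, gives $2w=\sigma H_\Omega$.

By \eqref{firstvar}, the integral varifold $(K,\theta)$ has mean curvature vector $-2w\nu/(\sigma\theta)$ on $\partial^*\Omega$ and $0$ elsewhere. So (R6) also gives $2w=\theta\sigma H_\Omega$, and therefore $(\theta-1)w=0$ a.e.\ on $\partial^*\Omega$. The regularity statement follows from (R4), since $\bar p>d-1$.
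\end{proof}

\begin{corollary}\label{cor:Le}
Let $d\in\{2,3\}$ and let $\Gamma$ be fixed. Let $u_\eps\in H^2$, with $F'(u_\eps)\in L^2$, satisfy the Neumann condition, have bounded energy and converge in $L^1$ to $2\chi_\Omega-1$, where $0<|\Omega|<|\Gamma|$. If the left-hand side below is finite, then $\Omega$ has a mean curvature and
\[
\liminf_{\eps\to0}\int_\Gamma|\nabla\LL u_\eps|^2\ge\frac{\sigma^2}4\inf\Big\{\int_\Gamma|\nabla\varphi|^2:\ \varphi\in H^1,\ \varphi=H_\Omega\text{ on }\partial^*\Omega\Big\}.
\]
\end{corollary}

\begin{proof}
Along a subsequence realising the lower limit, $w_\eps=\LL u_\eps$ is bounded in $H^1$ by Lemma \ref{lem:mean}. If $w$ is a weak cluster point, then $\varphi=2w/\sigma$ is admissible by Theorem \ref{thm:GT}(ii).
\end{proof}

\section{Passage to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We pull all functions back to $\Gamma_0$.

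\smallskip
\emph{Compactness.} By Proposition \ref{prop:apriori} and \eqref{MM}, all the functions $u_\eps(t)$ lie within $C\sqrt\eps$ of one compact subset of $L^2$, and $u_\eps$ is equicontinuous in time with values in $H^{-1}$. So a subsequence converges in $C^0_{L^2}$. The limit takes only the values $\pm1$, and (R1) bounds the perimeters. We may also assume $w_\eps\rightharpoonup w$ in $L^2_{H^1}$. The first equation of \eqref{CH} is linear, and (a) follows.

\smallskip
\emph{Fixed times.} Take $p=2$ if $d=3$ and $p=8/5$ if $d=2$. In both cases $d/2<p<d$ and $\bar p=4$. By Fatou's lemma, for a.e.\ $t$ the sequence $w_\eps(t)$ has a subsequence bounded in $H^1$. Every such subsequence has a further subsequence to which Theorem \ref{thm:GT} applies, always with the same set $\Omega(t)$. Hence $\Omega(t)$ has a mean curvature, and every weak cluster point of $w_\eps(t)$ lies in
\[
\mathcal A(t)=\big\{f\in H^1:\ 2f=\sigma H_{\Omega(t)}\ \ \Hd\text{-a.e.\ on }\partial^*\Omega(t)\big\}.
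\]
This is a nonempty affine subspace of $H^1$, and it is closed by (R3).

\smallskip
\emph{Identification of $w(t)$.} The cluster points at time $t$ need not equal $w(t)$, so we must show that $w(t)\in\mathcal A(t)$. For $M\in\mathbb N$ let $\lambda^M_\eps$ be the characteristic function of $\{t:\|w_\eps(t)\|_{H^1}\le M\}$. Let $(w^M,\lambda^M)$ be a weak cluster point of $(\lambda_\eps^Mw_\eps,\lambda^M_\eps)$ in $L^2(0,T;H^1\times\R)$. Chebyshev's inequality gives
\[
\int_0^T(1-\lambda_\eps^M)\big(1+\|w_\eps\|_{H^1}\big)\le C/M .
\]
So $(w^M,\lambda^M)\to(w,1)$ in $L^1$ as $M\to\infty$, and for a.e.\ $t$ along a subsequence. By Mazur's lemma, each $(w^M,\lambda^M)$ is the limit, for a.e.\ $t$, of convex combinations of $(\lambda^M_\eps w_\eps,\lambda_\eps^M)$ involving smaller and smaller $\eps$.

Fix $t$ outside the countably many null sets excluded so far. Let $\ell$ be a continuous linear functional on $H^1$ with constant value $b$ on $\mathcal A(t)$. By the statement about cluster points,
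\[
\lambda_\eps^M(t)\big(\ell(w_\eps(t))-b\big)\to0\qquad\text{as }\eps\to0 .
\]
Hence $\ell(w^M(t))=b\lambda^M(t)$, and letting $M\to\infty$ gives $\ell(w(t))=b$. By the Hahn--Banach theorem $w(t)\in\mathcal A(t)$. This proves (b).

\smallskip
\emph{Proof of (c).} For a.e.\ $t$, choose a subsequence with $w_\eps(t)\rightharpoonup f$ in $H^1$ and $\mu_\eps(t)\overset*\rightharpoonup\mu(t)$, and apply Theorem \ref{thm:GT}. By (b), $f=w(t)$ a.e.\ on $\partial^*\Omega(t)$. Also $w(t)\in L^4_{\rm loc}(\mu(t))$ by \eqref{ahlfors} and (R3). So the conclusions hold with $w(t)$ in place of $f$. If $\V=0$, then $R=0$ in Lemma \ref{lem:energy}, and the energy inequality follows by weak lower semicontinuity.
\end{proof}

\section{An example}\label{sec:example}

We show that Theorem \ref{thm:main} could not have been proved by establishing \eqref{EC}. Let $\Gamma=[0,1]\times S^1$ be a cylinder of circumference one, with axial coordinate $x$. Let it move tangentially with axial velocity
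\[
V=-\omega(t)\sin2\pi x ,
\]
where $0\le\omega\in C_c^\infty(0,1)$ is not identically zero. Take $T=2$, the quartic potential, and
\[
u_\eps(0)=q_0\big((|x-\lambda-\tfrac14|-\tfrac14)/\eps\big),\qquad\lambda\in[\lambda_0,\tfrac14].
\]
Here $\lambda_0>0$ is so small that the solution of
\begin{equation}\label{ode}
\dot s=-\pi^{-1}\omega(t)\cos2\pi s
\end{equation}
with $s(0)=\lambda_0$ reaches $0$ before time $1$. These data are well prepared: they approximate two circular interfaces, and $\E_\eps(0)\to2\sigma$.

\begin{proposition}
There are $\eps\to0$ and $\lambda=\lambda_\eps\in[\lambda_0,\frac14]$ such that the solutions converge as in Theorem \ref{thm:main} and \eqref{EC} fails.
\end{proposition}

\begin{proof}
Suppose that \eqref{EC} holds for every convergent sequence of this form, and consider one of them. By uniqueness the solutions depend only on $x$ and $t$. Let $N(t)$ be the number of jumps of the limit $u(t)$ in $(0,1)$. It is lower semicontinuous, and $N\ge1$ because $u(t)$ has mean zero.

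By (R1) and \eqref{EC}, $\E_\eps\to\sigma N$ in $L^1(0,2)$. Proposition \ref{prop:apriori} then gives $N(t)\le N(t')+C(t-t')$ for $t'<t$ in a set of full measure containing $0$. As $N$ is integer valued, it is nonincreasing on that set. So $N\le2$ everywhere, and $J=\{N=2\}$ is relatively open.

For $t\in J$ the jumps are at $s(t)$ and $s(t)+\frac12$, with $0<s<\frac12$. By Theorem \ref{thm:main}(a), the flux $uV-w_x$ vanishes on the two outer intervals and is constant on the middle one. By (b), $w=0$ at both jumps. The constant is therefore the mean of $uV$ over the middle interval, and mass balance gives $\dot s=\int_s^{s+1/2}V\,dx$. This is \eqref{ode}.

Along \eqref{ode} the quantity $|s-\frac14|$ does not decrease. It must tend to $\frac14$ at any endpoint of a component of $J$ that is not in $J$. Hence $J$ is a single interval starting at $0$. Since $s$ is constant for $t\ge1$, either $J=[0,2]$ or $J\subset[0,1)$. Thus $\int_1^2\E_\eps\,dt$ tends to $2\sigma$ or to $\sigma$.

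The first case occurs for $\lambda=\frac14$ and the second for $\lambda=\lambda_0$. For fixed $\eps$ the integral depends continuously on $\lambda$. For small $\eps$ we can therefore choose $\lambda_\eps$ with $\int_1^2\E_\eps\,dt=\frac32\sigma$. A convergent subsequence gives a contradiction.
\end{proof}

\section{Concluding remarks}

The proof of Theorem \ref{thm:main}(b) uses the first equation of \eqref{CH} only to obtain bounded energy, a bound for $w_\eps$ in $L^2_{H^1}$, and convergence of $u_\eps(t)$ for a.e.\ $t$. The Gibbs--Thomson law therefore holds in the limit of any model with the same chemical potential for which these three facts are known.

Several questions are not settled here. We do not prove uniqueness of the limit after singularities, which is why convergence is along subsequences. The set $K$ may contain sheets outside $\partial^*\Omega$, with zero mean curvature, and we do not claim that \eqref{firstvar} remains true when they are discarded. If $\Gamma$ has a boundary, we make no statement about the contact angle. For $d\ge4$ the $H^1$ bound lies outside the range of Theorem \ref{thm:GT}. Finally, the double obstacle potential of \cite{CE21} does not satisfy $\mathbf{(A_F)}$ and would need a different barrier in Proposition \ref{prop:contact}.

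\end{document}
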